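\documentclass{elsarticle}
\usepackage{amsmath,amsfonts,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{DEF}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
We study the singular points of almost minimal boundaries for the $s$-perimeter, $0<s\le 1$, with a power modulus. Let $n_s$ be the first dimension with a singular minimal cone, so that the singular set has dimension at most $n-n_s$. We prove that outside a set of dimension at most $n-n_s-1$ the tangent cone is unique and the singular set lies in countably many $C^1$ submanifolds of dimension $n-n_s$. We also prove that a tangent cone with an isolated singularity is always unique. The first result includes the classical perimeter: an area minimizing boundary in $\R^n$ has unique tangent cones outside a set of dimension at most $n-9$.
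\end{abstract}

\title{Uniqueness of tangent cones for non-local almost minimal boundaries and the structure of the singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This article is about the singular points of non-local almost minimal boundaries. These were introduced by Caputo and Guillen \cite{CG10}, following the work of Caffarelli, Roquejoffre and Savin on minimizers \cite{CRS10}. They bound sets $E\subset\R^n$ that minimize the fractional perimeter $J_s$ up to a lower order error. We allow $s=1$, where $J_1$ is the usual perimeter.

It is shown in \cite{CG10} that $\partial E$ is $C^1$ near flat points. It is also shown there that at any $x\in\partial E$ the sets
\[
E_{x,r}=r^{-1}(E-x)
\]
converge to minimal cones along subsequences $r\to0$. This leaves open whether the limit depends on the subsequence, that is, whether $E$ has a definite shape at a singular point.

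Let $n_s$ be the least dimension in which there is a minimal cone other than a half-space. The singular set $\Sigma_E$ is empty if $n<n_s$, and has Hausdorff dimension at most $n-n_s$ otherwise. Our main result says that uniqueness can fail only on a set whose dimension is a full unit below this bound.

\begin{thm}\label{thm main}
Let $0<s\le1$ and $k=n-n_s\ge0$. Let $E$ be $(J_s,\rho,\delta)$-minimal in $\Omega\subset\R^n$, with $\rho(t)=\Lambda t^\alpha$, $\alpha>0$. There is a set $\mathcal N\subset\Sigma_E$, empty if $k=0$ and with
\[
\dim_{\mathcal H}\mathcal N\le k-1
\]
if $k\ge1$, such that $E$ has exactly one tangent cone $Z_x$ at every $x\in\Sigma_E\setminus\mathcal N$. Up to a rotation, $Z_x=K\times\R^k$ with $K$ smooth away from the origin. There are $c,C>0$, depending on $x$, such that for small $r$
\begin{equation}\label{eqn rate}
|(E_{x,r}\Delta Z_x)\cap B_1|\le C|\log r|^{-c}.
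\end{equation}
\end{thm}

This gives a description of the singular set itself.

\begin{thm}\label{thm main2}
In Theorem \ref{thm main}, the set $\Sigma_E\setminus\mathcal N$ is contained in a countable union of $k$-dimensional $C^1$ submanifolds.
\end{thm}

For cones with an isolated singularity there are no exceptional points, in any dimension.

\begin{thm}\label{thm main3}
Let $E$ be as above and $x\in\Sigma_E$. If one tangent cone at $x$ is smooth away from the origin, then it is the only one, and \eqref{eqn rate} holds.
\end{thm}

Savin and Valdinoci proved that $n_s\ge3$ \cite{SV13}, so tangent cones are unique outside a set of dimension at most $n-4$ for every $s$. For $s$ near $0$ one has $n_s\ge4$ \cite{Ts26}, and the bound becomes $n-5$. For $s$ near $1$ \cite{CV13}, and for $s=1$, one has $n_s\ge 8$ and the bound is $n-9$. Singularities do occur: $n_s\le8$ for every $s$ \cite{dPW26} (see \cite{NP26} for $s$ near $1$), and $n_s\le7$ for small $s$ \cite{P26}.\\

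In the classical theory, Theorem \ref{thm main3} for minimal surfaces is Simon's theorem \cite{S83}, which followed work of Allard and Almgren \cite{AA81}. Cylindrical tangent cones $K\times\R^k$ are known to be unique for special $K$; see Simon \cite{S94} and Sz\'ekelyhidi \cite{Sz20}. The closest result with no hypothesis on the cone is in Simon's paper \cite{S95}. For area minimizing boundaries it gives rectifiability of the singular set, and uniqueness of the tangent cone at $\mathcal H^{n-8}$-almost every point. Naber and Valtorta \cite{NV20} later proved that all strata are rectifiable. In these results the exceptional set in the top stratum has $\mathcal H^{n-8}$ measure zero, but may have dimension $n-8$. Theorems \ref{thm main} and \ref{thm main2} lower it to $n-9$, which to our knowledge is new even for minimizers of the perimeter. For $s<1$ the singular strata were studied in \cite{MSW19,WWW25}; we know of no earlier uniqueness theorem for singular tangent cones.\\

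The proof has three steps: 1) a \L ojasiewicz inequality for the energy of non-local cones; 2) an inequality near cylinders, which bounds the excess of density by the failure of $E$ to be invariant under dilations and under translations along the axis; 3) a summation over scales. The first two follow ideas of Simon \cite{S83,S95}. The additional difficulties are that the energy does not split into slices and that almost minimizers solve no equation. We handle the first with the extension of \cite{CS07}, and the second with a penalized problem in the spirit of \cite{CL12}.

The gain of one dimension comes from the third step. The monotonicity formula at one point controls only dilations. To control translations one uses it at $k+1$ points in general position, as in \cite{S95,CN13,NV20}. We observe that, since the excess is monotone, such points are needed only at a positive fraction of the scales. A measure of dimension larger than $k-1$ supplies them, up to exponentially small errors. The counting involved is related to the local entropy averages of \cite{HS12}.

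\bigskip
\textbf{Remark.} We do not prove that $\mathcal N$ is empty when $k\ge1$, and we do not determine $n_s$.\\

Section 2 contains the definitions and the known results that we use, and Section 3 lists some examples. Section 4 gives the monotonicity formula in the form we need. The \L ojasiewicz inequalities are proved in Section 5, and Theorem \ref{thm main3} in Section 6. Section 7 contains the proofs of Theorems \ref{thm main} and \ref{thm main2}.

\section{Definitions and notation}

For $0<s<1$ let
\[
L(A,B)=(1-s)\int_A\int_B\frac{dx\,dy}{|x-y|^{n+s}},\qquad
J_s(E;\Omega)=L(E\cap\Omega,E^c)+L(E\setminus\Omega,E^c\cap\Omega),
\]
and let $J_1(E;\Omega)$ be the perimeter of $E$ in $\Omega$. The boundary $\partial E$ is the set of points around which every ball meets both $E$ and $E^c$ in positive measure. The outer normal is $\nu$. For $s=1$, $H_E$ is the mean curvature, and for $s<1$
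\[
H_E(x)=\mathrm{p.v.}\int\frac{\chi_{E^c}(y)-\chi_E(y)}{|x-y|^{n+s}}\,dy .
\]

\begin{DEF}[\cite{CG10}]
A set $E$ of locally finite energy is $(J_s,\rho,\delta)$-minimal in $\Omega$ if
\[
J_s(E;\Omega)\le J_s(F;\Omega)+\rho(r)r^{n-s}
\]
whenever $x\in\partial E\cap\Omega$, $r<\min(\delta,d(x,\partial\Omega))$ and $E\Delta F\subset B_r(x)$. Its singular set $\Sigma_E$ consists of the points of $\partial E\cap\Omega$ near which $\partial E$ is not a $C^1$ hypersurface.
\end{DEF}

We fix $\alpha$, and may assume $\alpha\le s$. For $0\le\Lambda\le1$, let $\mathcal M(\Lambda)$ be the class of sets with $0\in\partial E$ that are $(J_s,\Lambda t^\alpha,100)$-minimal in $B_{100}$. In the setting of Theorem \ref{thm main}, $E_{x,r}\in\mathcal M(\Lambda r^\alpha)$ for small $r$, locally uniformly in $x\in\partial E\cap\Omega$.

A \emph{minimal cone} is a cone with $0$ on its boundary that minimizes $J_s$ in every ball. A \emph{tangent cone} at $x$ is an $L^1_{loc}$ limit of $E_{x,r_j}$ with $r_j\to0$.

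The following notation lets us treat $s<1$ and $s=1$ together.

\begin{DEF}
If $s<1$, put $a=1-s$ and $X=(x,z)\in\R^n\times[0,\infty)$. Let $U$ be the bounded solution of $\dv(z^a\nabla U)=0$ with trace $\chi_E-\chi_{E^c}$, and set
\[
\mu_E=z^a|\nabla U|^2dX,\qquad \n=\frac{\nabla U}{|\nabla U|},\qquad\kappa=2,\qquad \dv_a\xi=\dv\xi+\frac{a\,\xi_z}{z}.
\]
If $s=1$, put $X=x$, $\mu_E=\mathcal H^{n-1}\llcorner\partial^*E$, $\n=\nu$, $\kappa=1$ and $\dv_a=\dv$.

A vector field $\xi(X)$ is admissible if it is $C^1$, has compact support and, when $s<1$, its last component $\xi_z$ vanishes on $\{z=0\}$. For such a field we define
\[
\delta\mu_E(\xi)=\int\big(\dv_a\xi-\kappa\,\n\cdot D\xi\,\n\big)\,d\mu_E .
\]
Finally, with $h(t)=(1-t)_+^4$, we set $\Phi(E)=\int h(|X|^2)\,d\mu_E$.
\end{DEF}

Balls in the variable $X$ are also written $B_R$. We use the following known facts; for $s=1$ see \cite{T84,M12}.\\

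\emph{F1) Compactness} (\cite{CRS10}, \cite[Section 4]{CG10}). On $\mathcal M(1)$ the quantities $J_s(E;B_{10})$, $\mu_E(B_{10})$ and $\|\chi_E\|_{H^{s/4}(B_{10})}$ are bounded. Suppose that $0\in\partial E_j$ and that $E_j$ is $(J_s,\Lambda_jt^\alpha,R_j)$-minimal in $B_{R_j}$, with $\Lambda_j\to0$ and $R_j\to\infty$. Then a subsequence converges in $L^1_{loc}$ to a minimizer $Z$ with $0\in\partial Z$, and $\mu_{E_j}\to\mu_Z$ weakly.

(For $s<1$ the last point is proved as for minimizers. Replacing $E_j$ by $Z$ in $B_R$ gives $J_s(E_j;B_R)\to J_s(Z;B_R)$. Hence the characteristic functions converge strongly in $H^{s/2}_{loc}$, and the extensions converge strongly in energy.)\\

\emph{F2) Flat boundaries} (\cite[Theorem 1.1 and Section 4]{CG10}; see also \cite{DSVV26}). Suppose that sets $E_j$ are almost minimal in an open set with a common power modulus, and converge there in $L^1$ to a set $Z$ with smooth boundary. Then on compact subsets, for large $j$, $\partial E_j$ is a graph over $\partial Z$, and these graphs tend to zero in $C^{1,\alpha'}$ for some $\alpha'>0$. In particular, no tangent cone at a singular point is a half-space.\\

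\emph{F3) Higher regularity} (\cite{F20}; see also \cite{BFV14}). If $\partial F$ is a Lipschitz graph in a ball and $H_F=g$ weakly, with $g\in C^{N+1}$, then the graph is $C^N$ in a smaller ball, with estimates.\\

\emph{F4) Extension} (\cite[Section 7]{CRS10}). Let $s<1$ and $E\Delta F\Subset B_R$. If $V$ has trace $\chi_F-\chi_{F^c}$ and $V-U$ has compact support, then
\[
\int z^a\big(|\nabla V|^2-|\nabla U|^2\big)\,dX\ge c_{n,s}\big(J_s(F;B_R)-J_s(E;B_R)\big).
\]

\emph{F5) Dimension reduction} (\cite[Section 10]{CRS10}, \cite[Section 7]{CG10}, \cite{W97}). The cone $K\times\R^k$ is minimal if and only if $K$ is. Every minimal cone in $\R^{n_s}$ is smooth away from the origin. For $k\ge1$, the points of $\partial E$ at which no tangent cone is invariant along a $k$-dimensional subspace form a set of dimension at most $k-1$. This last statement is the Federer--Almgren stratification, which uses only F1 and the monotonicity formula.

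\section{Examples}

The theorems apply to each of the following classes. Their almost minimality is checked in \cite[Section 3]{CG10}, and in \cite{T84} for $s=1$.\\

\textbf{Example 1. [Minimizers]} Here $\Lambda=0$. For $s=1$ and $n=9$, Theorems \ref{thm main} and \ref{thm main2} say that, outside a set of Hausdorff dimension zero, an area minimizing boundary has unique tangent cones and its singular points lie on countably many $C^1$ curves.\\

\textbf{Example 2. [Prescribed mean curvature]} Minimizers of $J_s(E)+\int_Eg$, with $g\in L^p$ and $p>n/s$, are covered with $\alpha=s-n/p$. No continuity of $g$ is needed, and no analyticity.\\

\textbf{Example 3. [Obstacles]} A minimizer among the sets containing a given obstacle is covered whenever the obstacle is itself almost minimal with a power modulus, for instance when it is smooth.

\section{First estimates: monotonicity and the motion of blow ups}

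An almost minimizer satisfies the identities of a stationary set, up to the square root of the modulus.

\begin{lem}\label{lem stationary}
If $E\in\mathcal M(\Lambda)$ and $\xi$ is admissible with support in $B_8$, then
\begin{equation}\label{eqn stationary}
|\delta\mu_E(\xi)|\le C\Lambda^{1/2}\|\xi\|_{C^1}.
\end{equation}
For any set $F$ of locally finite energy whose boundary is $C^2$ near the support of $\xi$,
\begin{equation}\label{eqn first variation}
\delta\mu_F(\xi)=c\int_{\partial F}H_F\,\xi\cdot\nu,\qquad c=c(n,s)>0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\|\xi\|_{C^1}=1$ and $T_t=\mathrm{id}+t\xi$, with $|t|$ small. If $s<1$, a change of variables shows that the energy of $U\circ T_t^{-1}$ exceeds that of $U$ by $t\,\delta\mu_E(\xi)+O(t^2)$. If $s=1$, the same holds for the perimeter of $T_t(E)$. By F4 and almost minimality,
\[
t\,\delta\mu_E(\xi)+Ct^2\ge-C\Lambda .
\]
Optimizing in $t$ gives \eqref{eqn stationary}.

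For \eqref{eqn first variation} with $s<1$, apply F4 to the same deformation of $F$. Both sides vanish at $t=0$, so their derivatives there agree. The derivative of the right side is the first variation of $J_s$, computed in \cite[Section 6]{FFMMM15}. The case $s=1$ is classical.
\end{proof}

Now let $E$ be as in Theorem \ref{thm main}. In what follows $x$ ranges over a compact subset of $\partial E\cap\Omega$ and $r$ is small. We measure how far $E_{x,r}$ is from being a cone by
\[
q(x,r)=\int_{B_8}(X\cdot\n)^2\,d\mu_{E_{x,r}} .
\]
By scaling, $q(x,r')\le C_b\,q(x,r)$ when $r/b\le r'\le r$.

\begin{lem}[Monotonicity formula]\label{lem monotonicity}
The limit $\Theta(x)=\lim_{r\to0}\Phi(E_{x,r})$ exists. For a suitable constant $A$, the function
\[
W(x,r)=\Phi(E_{x,r})-\Theta(x)+Ar^{\alpha/2}
\]
is non-negative and non-decreasing in $r$, and
\begin{equation}\label{eqn drop}
q(x,r)\le C\big(W(x,32r)-W(x,r)\big).
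\end{equation}
\end{lem}

\begin{proof}
We have $\Phi(E_{x,r})=r^{s-n}\int h(|X-x|^2/r^2)\,d\mu_E$, and $\dv_aX-\kappa=n-s$. Differentiating gives
\begin{equation}\label{eqn monotonicity}
r\partial_r\Phi(E_{x,r})=2\kappa\int|h'(|X|^2)|(X\cdot\n)^2\,d\mu_{E_{x,r}}-\delta\mu_{E_{x,r}}\big(h(|X|^2)X\big).
\end{equation}
The last term is $O(r^{\alpha/2})$ by \eqref{eqn stationary}, which proves the monotonicity. Since $|h'(|X|^2)|\ge c$ on $B_{1/2}$, integration over $[16r,32r]$ gives \eqref{eqn drop}.
\end{proof}

By \eqref{eqn monotonicity}, a minimizer $Z$ with $\Phi(Z_{0,r})$ independent of $r$ is a cone. With F1, this shows that every tangent cone $Z$ at $x$ is a minimal cone and that $\Phi(Z)=\Theta(x)$.

Next we show that $q^{1/2}$ bounds the speed at which the blow ups move.

\begin{lem}\label{lem trace}
Let $F\in\mathcal M(1)$, $\varphi\in C^2_c(B_6)$ and $e\in\R^n$. Then
\begin{align*}
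\Big|\int_F\dv(\varphi x)\Big|&\le C\|\varphi\|_{C^2}\Big(\int_{B_7}(X\cdot\n)^2d\mu_F\Big)^{1/2},\\
\Big|\int_F\partial_e\varphi\Big|&\le C\|\varphi\|_{C^2}\Big(\int_{B_7}(e\cdot\n)^2d\mu_F\Big)^{1/2}.
\end{align*}
\end{lem}

\begin{proof}
For $s=1$ use the divergence theorem. For $s<1$ let $w=z^s\varphi(x)\zeta(z)$, where $\zeta$ is smooth, equals $1$ near $0$ and vanishes for $z\ge1$. Since $z^a\partial_zz^s=s$, we have $|\dv(z^a\nabla w)|\le Cz^a\|\varphi\|_{C^2}$, and Green's formula gives
\[
\int U\dv(z^a\nabla w)\,dX=-s\int U(x,0)\varphi(x)\,dx .
\]
The same identity holds for $U(\lambda X)$ and for $U(X+te)$. Differentiate at $\lambda=1$ and at $t=0$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{cor}\label{cor motion}
There is $c>0$ such that for $r'<r$
\[
|(E_{x,r'}\Delta E_{x,r})\cap B_5|\le C\Big(\int_{r'}^rq(x,t)^{1/2}\frac{dt}t\Big)^c .
\]
In particular, the tangent cone at $x$ is unique and \eqref{eqn rate} holds as soon as
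\begin{equation}\label{eqn Dini}
\int_0^rq(x,t)^{1/2}\frac{dt}t\le C|\log r|^{-c}\quad\text{for some $c,C>0$ and all small $r$.}
\end{equation}
\end{cor}

\begin{proof}
By Lemma \ref{lem trace}, $|r\partial_r\int_{E_{x,r}}\varphi|\le C\|\varphi\|_{C^2}\,q(x,r)^{1/2}$. This bounds $\chi_{E_{x,r'}}-\chi_{E_{x,r}}$ in the dual of $C_c^2(B_6)$. Interpolate with the $H^{s/4}$ bound in F1.
\end{proof}

\section{\L ojasiewicz inequalities near cones and cylinders}

By \eqref{eqn drop}, $q$ is summable over dyadic scales, but \eqref{eqn Dini} asks for $q^{1/2}$ to be summable. The difference will be made up by inequalities of the form $W^\beta\le Cq$. It is essential that $\beta<2$.

In this section $K\subset\R^d$, $d\ge3$, is a minimal cone which is smooth away from the origin, and constants may depend on $K$. Let $\Gamma=\partial K\cap S^{d-1}$. Near $\Gamma$ we use the normal coordinates
\[
e(p,t)=p\cos t+\nu(p)\sin t,\qquad p\in\Gamma,\ |t|<t_0,
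\]
in which the volume element of the sphere is $j(p,t)\,dp\,dt$. The function $j$ is a trigonometric polynomial in $t$.

For small $f:\Gamma\to\R$, let $K_f$ be the cone near $K$ whose link is bounded by $\{e(p,f(p))\}$. Let $\mathcal E(f)$ be the area of this hypersurface if $s=1$. If $s<1$, let it be the integral of $z^a|\nabla U|^2$ over the unit half-sphere, where $U$ is the extension associated with $K_f$. In both cases $\Phi(K_f\times\R^k)$ is a fixed positive multiple of $\mathcal E(f)$. Put
\[
M(f)(p)=j(p,f(p))\,H_{K_f}\big(e(p,f(p))\big).
\]

\begin{lem}\label{lem Lojasiewicz}
There is $\theta\in(0,1/2]$ such that, for $f$ small in $C^3(\Gamma)$,
\[
|\mathcal E(f)-\mathcal E(0)|^{1-\theta}\le C\|M(f)\|_{C^1(\Gamma)} .
\]
\end{lem}

\begin{proof}
For $s=1$ this is \cite[Theorem 3]{S83}. Let $s<\lambda<1$, $\mathcal X=C^{1,\lambda}(\Gamma)$ and $\mathcal Y=C^{\lambda-s}(\Gamma)$, embedded in $\mathcal X^*$ by the $L^2$ pairing. We use the abstract form of Simon's inequality \cite[Theorem 2]{FM20}. It says that if the gradient of $\mathcal E$ is an analytic map from a neighborhood of $0$ in $\mathcal X$ to $\mathcal Y$, vanishes at $0$, and has there a derivative which is Fredholm of index zero, then the inequality holds near $0$ with the $\mathcal Y$ norm of the gradient. We check these hypotheses.\\

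\noindent\emph{The gradient.} Let $\psi$ be a radial cutoff. Since $U$ is homogeneous of degree zero, $\int z^a\psi|\nabla U|^2=\int z^a\nabla U\cdot\nabla(\psi U)$. This is a multiple of $\int\psi u(-\Delta)^{s/2}u$, where $u$ is the trace of $U$. Hence, with $A_f=K_f\cap S^{d-1}$,
\[
\mathcal E(f)=c\int_{A_f}\int_{S^{d-1}\setminus A_f}\mathsf k(|p-p'|)\,dp\,dp',\qquad
\mathsf k(\ell)=\int_0^\infty\frac{r^{d-1}\,dr}{((r-1)^2+r\ell^2)^{(d+s)/2}} .
\]
The non-local curvature of $A_f$ for the kernel $\mathsf k$ is exactly $H_{K_f}$. The first variation formula therefore reads $\mathcal E'(f)\varphi=c\int_\Gamma M(f)\varphi$. Moreover $M(0)=0$, since $K$ is minimal.\\

\noindent\emph{Analyticity.} Parametrize $\partial K_f$ by $\Psi(rp)=r\,e(p,f(p))$. Let $\mathsf N(y)$ be the cross product of the derivatives of $\Psi$ along an oriented orthonormal frame of $\partial K$ at $y$. By the divergence theorem,
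\[
H_{K_f}(\Psi(p))=\frac2s\int_{\partial K}I(p,y)\,dy,\qquad
I(p,y)=\frac{(\Psi(y)-\Psi(p))\cdot \mathsf N(y)}{\big[(\Psi(y)-\Psi(p))\cdot(\Psi(y)-\Psi(p))\big]^{(d+s)/2}} .
\]
Now let $f$ be complex valued and small in $\mathcal X$, with the products taken bilinearly. The bracket has real part at least $|p-y|^2/2$, so $I$ is holomorphic in $f$. Since $\mathsf N(y)$ annihilates the derivatives of $\Psi$ at $y$, for $|y|\le2$ we have
\[
|I|\le C|p-y|^{1+\lambda-d-s},\qquad|\nabla_pI|\le C|p-y|^{\lambda-d-s}.
\]
Since $\Psi(y)\cdot \mathsf N(y)=0$, both quantities are $O(|y|^{-d-s})$ for $|y|\ge2$. To compare the integrals at $p$ and $p'$, use the first bound where $|y-p|\le2|p-p'|$ and the second elsewhere. As $\partial K$ has dimension $d-1$, this bounds the integral in $C^{\lambda-s}(\Gamma)$. Thus $M$ is bounded into $\mathcal Y$ on a complex ball of $\mathcal X$, and its value at each point $p$ is holomorphic in $f$. By Cauchy's formula, $M$ is analytic.\\

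\noindent\emph{The derivative.} The map $M'(0)$ is the Jacobi operator of $K$ (see \cite{DPW18,FFMMM15}), acting on functions that are homogeneous of degree one. Integrating in the radial variable gives
\[
M'(0)\varphi(p)=2\,\mathrm{p.v.}\int_\Gamma\big(\varphi(p)-\varphi(p')\big)\,\mathsf k(|p-p'|)\,dp'+b(p)\varphi(p),
\]
with $b$ smooth. The substitution $\tau=(r-1)/\sqrt r$ gives $\mathsf k(\ell)=\int_\R g(\tau)(\tau^2+\ell^2)^{-(d+s)/2}d\tau$, with $g$ smooth and positive. Expanding $g$ at $0$, we find that $\mathsf k(\ell)\sim\sum_{i\ge0}c_i\ell^{1-d-s+2i}$ modulo a smooth function of $\ell^2$, with $c_0>0$. So $M'(0)$ is a symmetric elliptic pseudodifferential operator of order $1+s$ on the closed manifold $\Gamma$. It is therefore Fredholm of index zero from $\mathcal X$ to $\mathcal Y$.
\end{proof}

We turn to sets near the cylinder $Z=K\times\R^k$, where $k\ge0$ and $n=d+k$. Write $x=(x',y)\in\R^d\times\R^k$. Let $X'$ be $X$ with its $y$ component replaced by zero, and let $\n_y$ be the $y$ component of $\n$. Define
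\[
Q(E)=\int_{B_7}\big((X\cdot\n)^2+|\n_y|^2\big)\,d\mu_E .
\]

\begin{thm}[\L ojasiewicz inequality near cylinders]\label{thm cylinder}
There are $\beta\in(1,2)$ and $\varepsilon,c,C>0$ such that, if $E\in\mathcal M(\Lambda)$, $\Lambda\le\varepsilon$ and $|(E\Delta Z)\cap B_5|\le\varepsilon$, then
\[
|\Phi(E)-\Phi(Z)|^\beta\le C\big(Q(E)+\Lambda^c\big).
\]
\end{thm}

\begin{proof}
Nothing is known about the regularity of $E$ near the axis $\{x'=0\}$. In the first step we express $\Phi(E)$ as an integral over a region away from the axis. In the second we approximate $E$ there by a smooth cylindrical cone, and in the third we compare the extensions. In the last step we check that the first order terms cancel.

Write $Q=Q(E)$. Since $\Phi$ is bounded, we may assume that $Q$ is small. The exponent $c>0$ may decrease from line to line. With $r=|X'|$, let
\[
\mathcal A'=\{\tfrac14\le r\le1,\ |y|\le1\},\qquad\mathcal A=\{\tfrac18<r<2,\ |y|<2\}.
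\]

\noindent\emph{Step 1.} Let $\zeta_0(r)$ be a smooth cutoff, equal to $1$ for $r\le1/4$ and to $0$ for $r\ge1/2$. Put
\[
g(r,y)=\zeta_0(r)\int_0^1h(t^2r^2+|y|^2)\,t^{d-s-1}dt,\qquad
\psi(r,y)=h(r^2+|y|^2)-(d-s)g-r\partial_rg .
\]
Integrating $\partial_t\big(t^{d-s}h(t^2r^2+|y|^2)\big)$ over $[0,1]$ shows that $\psi=0$ for $r\le1/4$. So $\psi$ is a $C^2$ function supported in $\mathcal A'$. A direct computation gives
\[
\delta\mu_E(gX')=\int\Big((d-s)g+r\partial_rg+\kappa g|\n_y|^2-\kappa(X'\cdot\n)(\nabla g\cdot\n)\Big)d\mu_E .
\]
We have $X'\cdot\n=X\cdot\n-y\cdot\n_y$ and $|\nabla g\cdot\n|\le C(|X'\cdot\n|+|\n_y|)$. So the last two terms contribute $O(Q)$, and \eqref{eqn stationary} yields
\begin{equation}\label{eqn step one}
\Phi(E)=\int\psi\,d\mu_E+O(Q+\Lambda^{1/2}).
\end{equation}
For any cone $\hat E=K_f\times\R^k$, minimal or not, the image of $\mu_{\hat E}$ in the variables $(r,y)$ is a multiple of $r^{d-s-1}dr\,dy$. Since $\int_0^\infty\partial_r(r^{d-s}g)\,dr=0$,
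\begin{equation}\label{eqn step one cone}
\Phi(\hat E)=\int\psi\,d\mu_{\hat E}.
\end{equation}

\noindent\emph{Step 2.} Fix $\gamma\in(0,1)$ with $(1-\gamma)^2>1-\theta$, where $\theta$ comes from Lemma \ref{lem Lojasiewicz}. Then fix $N\ge5$ so large that the following interpolation statement holds.
\begin{quote}
(I) If $v$ is bounded in $C^{N-2}$ and $|\int v\varphi|\le\omega\|\varphi\|_{C^2}$ for all $\varphi\in C_c^2$, with $\omega\le1$, then $\|v\|_{C^1}\le C\omega^{1-\gamma}$ on compact subsets.
\end{quote}
Set $\eta=Q^{(1-\gamma)/2}+\Lambda^c$.\\

\emph{Claim.} There is a function $f$ on $\Gamma$, bounded in $C^N$ and small in $C^3$, and there is a $C^1$ diffeomorphism $T=\mathrm{id}+\xi$ of $\R^n$ which preserves $|x'|$ and $y$, such that $\hat E=K_f\times\R^k$ satisfies
\begin{equation}\label{eqn step two}
\|\xi\|_{C^1}\le C\eta,\qquad\chi_E\circ T=\chi_{\hat E}\quad\text{on }\{\tfrac18\le|x'|\le2,\ |y|\le2\}.
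\end{equation}

\emph{Proof of the claim.} The boundary of $E$ need not be $C^2$, so we first replace it by a smoother one. Fix an integer $l>n+N+1$, and let $F$ minimize
\[
J_s(F;B_6)+\|\chi_F-\chi_E\|_{H^{-l}(\R^n)}^2
\]
among the sets with $F\Delta E\subset B_5$. Comparing with $E$ and using its almost minimality, we get $J_s(F;B_6)\le C$ and $\|\chi_F-\chi_E\|^2_{H^{-l}}\le C\Lambda$. Interpolation with the resulting $H^{s/4}$ bound gives $|E\Delta F|\le C\Lambda^c$.

The kernel of $(1-\Delta)^{-l}$ is bounded in $C^{N+1}$. Hence $F$ is almost minimal in $B_5$ with modulus $Ct^s$. Its curvature is a multiple of $(1-\Delta)^{-l}(\chi_E-\chi_F)$, which is bounded in $C^{N+1}$.

Let $\varepsilon$ be small. By F2, in the region $\frac1{32}<|x'|<3$, $|y|<3$, the two boundaries are graphs
\[
\big(r\,e(p,f_E(p,r,y)),\,y\big),\qquad\big(r\,e(p,f_F(p,r,y)),\,y\big),
\]
with $f_E$ and $f_F$ small in $C^{1,\alpha'}$. By F3, $f_F$ is bounded in $C^N$. Since $f_E-f_F$ is $O(\Lambda^c)$ in $L^1$, interpolation gives $\|f_E-f_F\|_{C^1}\le C\Lambda^c$.

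Let $G(p,r,y)=\int_0^{f_F}j(p,t)\,dt$. Apply Lemma \ref{lem trace} to $E$, with test functions that do not depend on the normal coordinate $t$ near the graphs. Replacing $E$ by $F$ on the left side costs $C\Lambda^c\|\varphi\|_{C^1}$. We find that $r\partial_rG+y\cdot\nabla_yG$ and $\nabla_yG$ satisfy the hypothesis of (I), with $\omega=C(Q^{1/2}+\Lambda^c)$. Therefore $\partial_rf_F$ and $\nabla_yf_F$ are $O(\eta)$ in $C^1$ for $\frac1{16}\le r\le\frac52$, $|y|\le\frac52$.

Put $f=f_F(\cdot,1,0)$. It is bounded in $C^N$ and small in $C^1$, hence small in $C^3$. On the last region, $\|f_E-f\|_{C^1}\le C\eta$. In the coordinates $(p,t,r,y)$, define $T$ by
\[
t\mapsto t+\zeta_1(t,r,y)\big(f_E(p,r,y)-f(p)\big),
\]
where $\zeta_1$ is a fixed cutoff, equal to $1$ for $|t|\le t_0/2$, $\frac18\le r\le2$, $|y|\le2$. This proves the claim.\\

\noindent\emph{Step 3.} This step is needed only for $s<1$. Extend $T$ by $T(x,z)=(T(x),z)$, so that it preserves $r$, $y$ and $z$. Let $U$ and $\hat U$ be the extensions associated with $E$ and $\hat E$, and put $V=U\circ T-\hat U$. We show that
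\begin{equation}\label{eqn step three}
\int_{\mathcal A'}z^a|\nabla V|^2\,dX\le C\eta^2 .
\end{equation}

Write $\|\cdot\|$ for the norm of $L^2(\mathcal A,z^adX)$, and $\nabla_*=(\partial_r,\nabla_y)$. By \eqref{eqn step two}, $V$ has zero trace on $\mathcal A\cap\{z=0\}$. Since $\nabla_*\hat U=0$ and $\|\nabla_*U\|^2\le CQ$, we have $\|\nabla_*V\|\le C\eta$.

Let $\zeta(r,y)$ be a cutoff, equal to $1$ on $\mathcal A'$ and vanishing near the lateral boundary of $\mathcal A$. We use the Poincar\'e inequality in the variables $(r,y)$, and then the weighted Poincar\'e inequality on half-spheres for functions of zero trace. This gives
\[
\|V\|\le C\big(\|\chi_{\mathcal A'}V\|+\eta\big)\le C\big(\|\zeta\nabla V\|+\eta\big).
\]
The function $U\circ T$ solves $\dv(z^a\mathsf A\nabla(U\circ T))=0$, where
\begin{equation}\label{eqn matrix}
\mathsf A=\det(DT)\,DT^{-1}(DT^{-1})^t=(1+\dv\xi)\,\mathrm{Id}-D\xi-D\xi^t+O(\eta^2).
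\end{equation}
Subtract the equation for $\hat U$ and test with $\zeta^2V$. The product $\nabla\zeta\cdot\nabla V$ involves only $\nabla_*V$, so
\[
\|\zeta\nabla V\|^2\le C\eta\|\nabla(\zeta^2V)\|+C\|V\|\,\|\nabla_*V\|\le C\eta\big(\|\zeta\nabla V\|+\eta\big).
\]
This proves \eqref{eqn step three}.\\

\noindent\emph{Step 4.} Let $Y$ be a $C^1$ vector field supported in $\mathcal A'$, with $Y_z\equiv0$ if $s<1$. Change variables by $T$, using \eqref{eqn step three} if $s<1$. We get $\delta\mu_{\hat E}(Y)=\delta\mu_E(Y\circ T^{-1})+O(\eta\|Y\|_{C^1})$. By \eqref{eqn stationary},
\begin{equation}\label{eqn almost critical}
|\delta\mu_{\hat E}(Y)|\le C\eta\|Y\|_{C^1}.
\end{equation}
We use this estimate twice.

First, let $Y$ be the coordinate field $\partial_t$, multiplied by a function $\varphi(p)$ and a fixed cutoff. The curvature of $\hat E$ is a constant multiple of that of $K_f$, so \eqref{eqn first variation} gives $|\int_\Gamma M(f)\varphi|\le C\eta\|\varphi\|_{C^1}$. Since $f$ is bounded in $C^N$, $M(f)$ is bounded in $C^{N-2}$. By (I) and Lemma \ref{lem Lojasiewicz},
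\begin{equation}\label{eqn cone energy}
|\Phi(\hat E)-\Phi(Z)|\le C\eta^{(1-\gamma)/(1-\theta)}.
\end{equation}

Second, we compare $E$ with $\hat E$. Let $\hat\n$ be the direction field of $\hat E$. Since $\psi$ depends only on $(r,y)$, we have $\psi\circ T=\psi$ and $\nabla\psi\cdot\hat\n=0$. We claim that
\begin{equation}\label{eqn expansion}
\int\psi\,d\mu_E=\int\psi\,d\mu_{\hat E}+\int\psi\,\big(\dv\xi-\kappa\,\hat\n\cdot D\xi\,\hat\n\big)\,d\mu_{\hat E}+O(\eta^2).
\end{equation}
For $s=1$ this is the expansion of the tangential Jacobian of $T$. For $s<1$ the left side equals $\int z^a\psi\,\mathsf A\nabla(\hat U+V)\cdot\nabla(\hat U+V)$. Expand it using \eqref{eqn matrix} and \eqref{eqn step three}. The only additional term is
\[
2\int z^a\psi\,\nabla\hat U\cdot\nabla V=2\int z^a\nabla\hat U\cdot\nabla(\psi V),
\]
and it vanishes because $\psi V$ has zero trace.

From $\psi\circ T=\psi$ we also get $\nabla\psi\cdot\xi=O(\eta^2)$. So the second integral on the right of \eqref{eqn expansion} is $\delta\mu_{\hat E}(\psi\xi)+O(\eta^2)$. By \eqref{eqn almost critical} and \eqref{eqn step two}, this is $O(\eta^2)$. Combining with \eqref{eqn step one}, \eqref{eqn step one cone} and \eqref{eqn cone energy},
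\[
|\Phi(E)-\Phi(Z)|\le C\big(Q+\Lambda^{1/2}+\eta^2+\eta^{(1-\gamma)/(1-\theta)}\big).
\]
The theorem follows with $\beta=2(1-\theta)/(1-\gamma)^2$, which lies in $(1,2)$.
\end{proof}

\begin{cor}\label{cor finite}
For fixed $k$, the density $\Phi(K\times\R^k)$ takes finitely many values as $K$ ranges over the minimal cones in $\R^{n_s}$.
\end{cor}

\begin{proof}
These cones form a compact set in $L^1_{loc}$, and they are smooth away from the origin. Theorem \ref{thm cylinder}, with $Q=\Lambda=0$, shows that the density is locally constant on this set.
\end{proof}

\section{Tangent cones with an isolated singularity are unique}

When $k=0$ there are no translations to control, and $Q(E_{x,r})\le q(x,r)$. It remains to check that the blow ups never leave the region where Theorem \ref{thm cylinder} applies. The argument is the usual one from \cite{S83}.

\begin{proof}[Proof of Theorem \ref{thm main3}]
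Let $K$ be the given cone. Since $x$ is singular, $n\ge n_s\ge3$. Take $\varepsilon,\beta,c$ from Theorem \ref{thm cylinder}, and let $\sigma=\alpha\min(c,1/2)$. Choose $r_0$, as small as we like, with $|(E_{x,r_0}\Delta K)\cap B_5|\le\varepsilon/2$. Put
\[
r_i=32^{-i}r_0,\qquad w_i=W(x,r_i)+r_i^\sigma\le1 .
\]

Suppose that $|(E_{x,r_i}\Delta K)\cap B_5|\le\varepsilon$ for all $i\le j$. Since $\Phi(K)=\Theta(x)$, Theorem \ref{thm cylinder} and \eqref{eqn drop} give
\begin{equation}\label{eqn recursion}
w_i^\beta+q(x,r_i)\le C(w_{i-1}-w_i),\qquad1\le i\le j .
\end{equation}
It follows that
\begin{equation}\label{eqn telescoping}
q(x,r_i)^{1/2}\le C(w_{i-1}-w_i)^{1/2}\le C\big(w_{i-1}^{1-\beta/2}-w_i^{1-\beta/2}\big).
\end{equation}
Indeed, if $w_i\ge w_{i-1}/2$, then $(w_{i-1}-w_i)^{1/2}\le C(w_{i-1}-w_i)w_{i-1}^{-\beta/2}$ by \eqref{eqn recursion}, and we use concavity. Otherwise the last bracket is at least $c\,w_{i-1}^{1-\beta/2}\ge c\,w_{i-1}^{1/2}$.

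Summing \eqref{eqn telescoping} gives
\[
\int_{r_{j+1}}^{r_0}q(x,t)^{1/2}\frac{dt}t\le C\big(W(x,32r_0)^{1/2}+w_0^{1-\beta/2}\big).
\]
If $r_0$ is small, independently of $j$, Corollary \ref{cor motion} yields $|(E_{x,r_{j+1}}\Delta E_{x,r_0})\cap B_5|\le\varepsilon/2$. By induction, \eqref{eqn recursion} holds for every $i$. Summing it gives $jw_j^\beta\le Cw_0$. Summing \eqref{eqn telescoping} over $i>j$ now gives \eqref{eqn Dini}, and Corollary \ref{cor motion} finishes the proof.
\end{proof}

By F5, this also proves Theorem \ref{thm main} when $k=0$.

\section{The exceptional set and the structure of the singular set}

Now let $k=n-n_s\ge1$. Heuristically, the argument is as follows. Suppose that \eqref{eqn Dini} fails on a set of dimension larger than $k-1$. At a positive fraction of the scales, this set is not concentrated near any $(k-1)$-plane. At those scales the excess at a point is controlled by the drop of the excess at the point and at its neighbors. This says little about any single point, because the drop may occur only at the neighbors. After averaging over the set, however, it becomes a closed inequality for the mean excess. The mean excess then decays so fast that \eqref{eqn Dini} holds at almost every point of the set, which is a contradiction.

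We say that points $x_0,\dots,x_k$ are \emph{$\tau$-independent at scale $r$} if, for $1\le i\le k$, we have $|x_i-x_0|\le r$ and the distance from $x_i$ to the affine span of $x_0,\dots,x_{i-1}$ is at least $\tau r$.

\begin{prop}\label{prop centers}
Let $S\subset\Sigma_E$ be a compact set on which $\Theta$ is constant, and let $\tau>0$. There are $\beta\in(1,2)$ and $\sigma,r_*,C>0$ such that, if $r\le r_*$ and $x_0,\dots,x_k\in S$ are $\tau$-independent at scale $r$, then
\[
W(x_0,r)^\beta\le C\Big(\sum_{i=0}^kq(x_i,r)+r^\sigma\Big).
\]
\end{prop}

\begin{proof}
The functions $W(\cdot,r)$ are continuous on $S$ and decrease to zero as $r\to0$. By Dini's theorem, they do so uniformly.

Suppose that the proposition is false. Then there are $r_j\to0$ and points $x_i^j$ which violate it with $\beta=2-1/j$, $\sigma=1/j$ and $C=j$. Let $E_j=E_{x_0^j,r_j}$ and $y_i^j=(x_i^j-x_0^j)/r_j$. For each $j$, rotate the coordinates so that $y_1^j,\dots,y_k^j$ span $\{0\}\times\R^k$.

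Along a subsequence, $E_j$ converges to a minimizer $Z$ and $y_i^j\to y_i$, where $y_0=0$ and $y_1,\dots,y_k$ are linearly independent. By F1 and the uniform convergence of $W$, we have $\Phi(Z_{y_i,R})=\Theta|_S$ for all $R>0$ and all $i$. So $Z$ is a cone with respect to each $y_i$. It follows that $Z=K\times\R^k$, where $K\subset\R^{n_s}$ is a minimal cone. By F5, $K$ is smooth away from the origin.

Since $y_i^j\cdot\n=X\cdot\n-(X-y_i^j)\cdot\n$ and $B_7\subset B_8(y_i^j)$, independence gives
\[
Q(E_j)\le C_\tau\sum_{i=0}^kq(x_i^j,r_j).
\]
For large $j$, Theorem \ref{thm cylinder} applies to $E_j$ and $Z$. It gives the stated inequality with some fixed $\beta<2$, $\sigma$ and $C$. As $W(x_0^j,r_j)\le1$, this is a contradiction.
\end{proof}

The next lemma finds independent points at many scales. It is a statement about measures only.

Let $m$ be a probability measure on $\R^n$ with compact support, and let $b$ be an integer. Denote by $\mathcal D_j$ the partition of $\R^n$ into half-open $b$-adic cubes of side $b^{-j}$, and by $r_j=\sqrt n\,b^{-j}$ their diameter. We ignore cubes of measure zero.

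\begin{DEF}
A child $I'\in\mathcal D_{j+1}$ of $I\in\mathcal D_j$ is heavy if $m(I')\ge b^{-2n}m(I)$. The cube $I$ is spread if, for every affine subspace $P$ of dimension at most $k-1$, it has a heavy child at distance more than $r_{j+1}$ from $P$. We let $g_N(x)$ be the number of $j\in\{0,\dots,N-1\}$ for which the cube of $\mathcal D_j$ containing $x$ is spread.
\end{DEF}

\begin{lem}\label{lem spread}
Suppose that $m(B_r(x))\le Cr^{k-1+\gamma}$ for all $x$ and $r$, where $\gamma>0$. If $b$ is large in terms of $n$ and $\gamma$, then for all $N$
\[
m\Big(\Big\{g_N\le\frac{\gamma N}{4n}\Big\}\Big)\le Cb^{-\gamma N/8}.
\]
\end{lem}

\begin{proof}
Consider the sum $\sum_{I'}(m(I')/m(I))^{1/2}$ over the children of a cube $I$. By the Cauchy--Schwarz inequality it is at most $b^{n/2}$. The children that are not heavy contribute at most $1$. If $I$ is not spread, it has at most $C_nb^{k-1}$ heavy children. In that case the sum is at most
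\[
1+(C_nb^{k-1})^{1/2}\le b^{(k-1)/2+\gamma/4}.
\]
The function $g_N$ is constant on each cube of $\mathcal D_N$. By induction on $N$,
\[
\sum_{I\in\mathcal D_N}m(I)^{1/2}\,b^{-ng_N(I)/2}\le Cb^{N((k-1)/2+\gamma/4)}.
\]
Since $m(I)^{1/2}\le Cb^{-N(k-1+\gamma)/2}$, it follows that $\int b^{-ng_N/2}\,dm\le Cb^{-\gamma N/4}$. Now apply Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $\mathcal N_1$ be the set of singular points at which no tangent cone is invariant along a $k$-dimensional subspace. By F5, $\dim_{\mathcal H}\mathcal N_1\le k-1$. At every other singular point, $\Theta$ takes one of the finitely many values in Corollary \ref{cor finite}.

Let $\mathcal N_2$ be the Borel set of singular points where $\Theta$ takes one of these values and \eqref{eqn Dini} fails. By Corollary \ref{cor motion} and F5, the conclusions of the theorem hold outside $\mathcal N=\mathcal N_1\cup\mathcal N_2$. It remains to show that $\dim_{\mathcal H}\mathcal N_2\le k-1$.

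Suppose not. By Frostman's lemma \cite[Theorem 8.8]{Mat95}, there are a compact set $S\subset\mathcal N_2$ on which $\Theta$ is constant, a number $\gamma>0$, and a probability measure $m$ on $S$ with $m(B_r(x))\le Cr^{k-1+\gamma}$. Fix $b\ge32$ as in Lemma \ref{lem spread}. Take $\beta$ and $\sigma$ from Proposition \ref{prop centers} with $\tau=1/b$. For large $j$ put
\[
W_j=W(\cdot,r_j),\qquad q_j=q(\cdot,r_j),\qquad w_j=\int W_j\,dm .
\]
By \eqref{eqn drop} and monotonicity, $q_j\le C(W_{j-1}-W_j)$. Hence
\begin{equation}\label{eqn total drop}
\sum_{j>J}\int q_j\,dm\le Cw_J .
\end{equation}

\noindent\emph{Step 1.} Let $I\in\mathcal D_j$ be spread. In each heavy child, select a point of $S$ where $q_j$ does not exceed its $m$-average over that child. At each selected point,
\[
q_j\le\frac{b^{2n}}{m(I)}\int_Iq_j\,dm .
\]
Given $x_0\in S\cap I$, the definition of a spread cube lets us choose $x_1,\dots,x_k$ among the selected points, one after another, so that $x_0,\dots,x_k$ are $1/b$-independent at scale $r_j$. Proposition \ref{prop centers} gives
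\[
W_j(x_0)^\beta\le C\Big(q_j(x_0)+\frac1{m(I)}\int_Iq_j\,dm+r_j^\sigma\Big).
\]
Let $S_j$ be the union of the spread cubes of $\mathcal D_j$. Integrating in $x_0$ and summing over these cubes,
\begin{equation}\label{eqn averaged}
\int_{S_j}W_j^\beta\,dm\le C\int q_j\,dm+Cr_j^\sigma .
\end{equation}

\noindent\emph{Step 2.} Fix an integer $\ell\ge12n/\gamma$, and apply Lemma \ref{lem spread} with $N=\ell J$. Outside a set of measure $Ce^{-cJ}$ we have $g_N\ge3J$. Such a point lies in $S_j$ for at least $J$ indices $j$ with $J<j<\ell J$, and $W_j\ge W_{\ell J}$ for each of them. Sum \eqref{eqn averaged} over $J<j<\ell J$. Using \eqref{eqn total drop}, the boundedness of $W$ and Jensen's inequality, we get
\[
J\,w_{\ell J}^\beta\le J\int W_{\ell J}^\beta\,dm\le Cw_J+CJe^{-cJ}.
\]
The sequence $w_J$ is non-increasing. So if $w_J=O(J^{-p})$ for some $p\ge0$, then $w_J=O(J^{-(p+1)/\beta})$. Starting from $p=0$, the iterates of $p\mapsto(p+1)/\beta$ increase to $1/(\beta-1)$, which is larger than $1$ because $\beta<2$. After finitely many steps we obtain
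\[
w_J\le CJ^{-p}\qquad\text{for some }p>1 .
\]

\noindent\emph{Step 3.} By \eqref{eqn total drop} and the Cauchy--Schwarz inequality,
\[
\sum_{J<j\le2J}\int q_j^{1/2}\,dm\le C(Jw_J)^{1/2}\le CJ^{-(p-1)/2}.
\]
Take $0<c<(p-1)/2$ and sum over dyadic $J$. We find that $\sum_jj^c\,q_j(x)^{1/2}$ is finite for $m$-almost every $x$. At such a point \eqref{eqn Dini} holds, because $q(x,r)\le Cq_j(x)$ for $r_{j+1}\le r\le r_j$. This contradicts $S\subset\mathcal N_2$.
\end{proof}

Finally, the rate of convergence lets us compare tangent cones at nearby points.

\begin{proof}[Proof of Theorem \ref{thm main2}]
Here we allow $k=0$. Exhaust $\Omega$ by increasing compact sets $\Omega_i$. For $i\ge2$, let $G_i$ be the set of $x\in\Sigma_E\cap\Omega_i$ for which there is a minimal cone $Z_x$, invariant along a $k$-dimensional subspace $P_x$, such that
\begin{equation}\label{eqn uniform rate}
|(E_{x,r}\Delta Z_x)\cap B_1|\le i\,|\log r|^{-1/i}\qquad\text{for }0<r\le1/i .
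\end{equation}
By Theorem \ref{thm main}, the sets $G_i$ cover $\Sigma_E\setminus\mathcal N$. The cone $Z_x$ is determined by \eqref{eqn uniform rate}, and it is not a half-space. By the definition of $n_s$, it is therefore not invariant along any direction outside $P_x$. Condition \eqref{eqn uniform rate} passes to limits in $x$ and $Z_x$. Hence $G_i$ is compact, and $Z_x$ and $P_x$ depend continuously on $x\in G_i$.

Let $x_j\ne x_j'$ be points of $G_i$ tending to $x$. Put $r_j=|x_j'-x_j|$, and suppose that $(x_j'-x_j)/r_j\to e$. By \eqref{eqn uniform rate}, both $E_{x_j,r_j}$ and $E_{x_j',r_j}$ converge to $Z_x$ in $L^1_{loc}$. Hence $Z_x-e=Z_x$. As $Z_x$ is a cone, it is invariant along $\R e$, so $e\in P_x$.

We have shown that $d(x'-x,P_x)=o(|x'-x|)$, uniformly for $x,x'\in G_i$. If $k=0$, this means that $G_i$ is finite. If $k\ge1$, then near each of its points $x$ the set $G_i$ is a graph over a closed subset of $P_x$, and the planes $P_{x'}$ define a first order Whitney jet for this graph. By Whitney's extension theorem, $G_i$ is locally contained in a $k$-dimensional $C^1$ submanifold.
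\end{proof}

\end{document}
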